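\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\CF}{\mathsf{f}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Rs}{\mathcal{R}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Pf}{Pf}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{On the Correlation Functions of the Characteristic Polynomials of Random Regular Graphs of Fixed Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the bulk asymptotics of all even order correlation functions of the characteristic polynomials of a uniformly random $d$-regular graph, for every fixed $d\ge3$. The answer is that of the Gaussian Orthogonal Ensemble multiplied by an explicit factor. In particular, the analog of the Keating--Snaith moment conjecture holds for Ihara zeta functions. The proof combines a Grassmann integral representation with a sharp inequality in the exterior algebra.
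\end{abstract}

\section{Introduction}
Moments of characteristic polynomials became a central topic of random matrix theory when Keating and Snaith \cite{KS} used them to model zeta functions. Their conjecture, extended to shifted moments in families in \cite{CFKRS}, says that a moment on the critical line splits asymptotically into a random matrix factor and an arithmetic factor. Such statements are hard to prove for all orders at once. Even for quadratic $L$-functions over $\mathbb F_q(t)$, the proof in \cite{BDPW,MPPR} needs $q$ to be large in terms of the order of the moment.

Here we solve the corresponding problem for regular graphs. Fix $d\ge3$, put $q=d-1$, and let $A$ be the adjacency matrix of a uniformly random simple $d$-regular graph on $n$ vertices, with $nd$ even. The limiting eigenvalue density of $A$ is the Kesten--McKay density \cite{Mc81}
\[
\rho(\lambda)=\frac{d\sqrt{4q-\lambda^2}}{2\pi(d^2-\lambda^2)},\qquad \abs{\lambda}\le2\sqrt q .
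\]
On this interval its logarithmic potential equals
\begin{equation}\label{V}
V(\lambda)=\int\log\abs{\lambda-x}\rho(x)\,dx=\frac q2\log q-\frac{d-2}{4}\log(d^2-\lambda^2).
\end{equation}
The Ihara zeta function $\zeta$ of the graph is an Euler product over primitive non-backtracking cycles. It satisfies \cite{Bass}
\[
\zeta(u)^{-1}=(1-u^2)^{n(d-2)/2}\det(1-uA+qu^2).
\]
Let $\abs{\lambda_0}<2\sqrt q$, and define $u$ by
\begin{equation}\label{u}
qu+u^{-1}=\lambda_0,\qquad \Im u>0 .
\end{equation}
Then $u$ lies on the critical circle $\abs u=q^{-1/2}$, and $\abs{\zeta(u)}^{-1}=\abs{\det(\lambda_0-A)}e^{-nV(\lambda_0)}$.

Jakobson, Miller, Rivin and Rudnick \cite{JMRR} conjectured that the local eigenvalue statistics of $A$ are those of the Gaussian Orthogonal Ensemble (GOE). For fixed $d$, rigidity and edge universality were proved by Huang, McKenzie and Yau \cite{HMY}. Bulk universality was proved very recently in \cite{OAI} and by He, Huang and Wang \cite{HHW}. These theorems describe typical graphs and do not control exponential moments of $\log\abs{\det(\lambda_0-A)}$. The expectation of a single characteristic polynomial is understood in several models of regular graphs \cite{MSS,HPS}. To our knowledge, even the order of magnitude of $\E\abs{\zeta(u)}^{-2}$ on the critical circle was not known for any fixed $d\ge3$.

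Much more is known for matrices with independent entries. Br\'ezin and Hikami \cite{BH} treated the GOE. For Wigner matrices the second correlation function was found in \cite{GK,Ko}, and the higher ones in the Hermitian case in \cite{Sh}. Afanasiev \cite{Af19} obtained all the correlation functions for non-Hermitian matrices with i.i.d.\ entries. His method is to write the determinants as Grassmann integrals and to attach a Hubbard--Stratonovich variable, commuting or anti-commuting, to \emph{every} monomial of the one-site Grassmann algebra. The sites then decouple, and one is left with a Laplace integral whose dimension does not depend on $n$. A functional version of this decoupling was used in physics by Mirlin and Fyodorov \cite{MF}.

In \cite{Af19} the variables attached to monomials of degree above two carry a small parameter. For bounded degree there is no such parameter. Accordingly, the results of \cite{Af16,AS} for weighted Erd\H os--R\'enyi graphs of bounded mean degree concern the second correlation function, and higher orders are reached in \cite{Af16} only when the degree tends to infinity. We adapt the method of \cite{Af19} to regular graphs and analyse the resulting integral with no small parameter.

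Let $m=2k$ and
\begin{equation}\label{fm}
\CF_m=\E\Bigl\{\prod_{j=1}^m\det(\lambda_j-A)\Bigr\},\qquad \lambda_j=\lambda_0+\frac{x_j}{n\rho(\lambda_0)},
\end{equation}
where $x_1,\dots,x_m$ are fixed real numbers. Let $J$ be the direct sum of $m$ blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Let $Sp(m)$ be the group of unitary matrices $W$ with $W^TJW=J$, and let $\mu$ be its Haar probability measure. Put $X=\diag\{x_1,x_1,\dots,x_m,x_m\}$ and $\Sigma=\diag\{I_m,-I_m\}$. The quantities which appear for the GOE \cite{BH} are
\[
\Phi_k(X)=\int_{Sp(m)}\exp\Bigl\{\frac{i\pi}{2}\tr XW^*\Sigma W\Bigr\}d\mu(W),\qquad
b_k=\prod_{j=1}^k\frac{(2j-1)!}{(2k+2j-1)!}.
\]
To describe the arithmetic factor $a_k$, set $w_l=\abs{1-u^l}^{4k}$ and
\begin{equation}\label{ak}
a_k^*=\prod_{\substack{0\le p,s\le 2k\\(p,s)\ne(0,0),(1,1)}}\abs{1-qu^p\bar u^s}^{-\frac12(-1)^{p+s}\binom{2k}{p}\binom{2k}{s}},\qquad
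a_k=a_k^*\,e^{\frac q2(1-w_1)+\frac{q^2}{4}(1-w_2)} .
\end{equation}
Finally, let $\nu=d(4q-\lambda_0^2)/(d^2-\lambda_0^2)$. Our main theorem reads as follows.

\begin{thm}\label{th1}
Fix $d\ge3$, $k\ge1$ and $\lambda_0\in(-2\sqrt q,2\sqrt q)$, and let $n\to\infty$ with $nd$ even. Then
\begin{enumerate}[label=(\roman*)]
\item the correlation function \eqref{fm} satisfies
\[
\CF_{2k}=a_k\,b_k\,(\nu n)^{2k^2}\exp\Bigl\{n\sum_{j=1}^{2k}V(\lambda_j)\Bigr\}\bigl(\Phi_k(X)+o(1)\bigr);
\]
\item in particular, for $u$ given by \eqref{u},
\[
\E\bigl\{\abs{\zeta(u)}^{-2k}\bigr\}=a_k\,b_k\,(\nu n)^{2k^2}(1+o(1)).
\]
\end{enumerate}
\end{thm}

\begin{rem}
For $k=1$ we have $b_1=1/6$, $\Phi_1=3(\sin x-x\cos x)/x^3$ with $x=\pi(x_1-x_2)$, and
$a_1^*=(d-\lambda_0)^2/\sqrt{(d-2)(4q-\lambda_0^2)}$.
\end{rem}

\begin{rem}
The factor $a_k$ has the form predicted by the Euler product. The number of $l$-cycles is asymptotically Poisson with mean $q^l/2l$, and each of them contributes $w_l$ to $\abs\zeta^{-2k}$. This suggests the divergent expression $\exp\{\sum_{l\ge3}\frac{q^l}{2l}(w_l-1)\}$. Expanding $w_l$, summing the logarithmic series formally and deleting the singular factor $(p,s)=(1,1)$ gives \eqref{ak}. This observation is not used in the proof.
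\end{rem}

The missing small parameter is replaced by an inequality. Let $\G_m$ be the complex Grassmann algebra with generators $\psi_1,\dots,\psi_{2m}$, with the norm in which the monomials are orthonormal. Let $\int h$ be the coefficient of $\psi_1\cdots\psi_{2m}$ in $h$.

\begin{thm}\label{th2}
Let $d\ge3$, $m\ge1$ and $c=e^{V(0)}=q^{q/2}d^{1-d/2}$. For every even $h\in\G_m$,
\begin{equation}\label{ineq}
\abs{\int h^d}\le c^m\norm h^d .
\end{equation}
Equality holds if and only if $h=\beta\exp\{\frac12\psi^T\Omega\psi\}$, where $\beta\in\mathbb C$ and $\sqrt q\,\Omega$ is antisymmetric and unitary.
\end{thm}

Related extremal problems for forms of a fixed degree go back to Yang \cite{Ya} and to \cite{IKKS}; we do not address them. We also do not treat the spectral edge or moments whose order is not an even integer.

Section~\ref{sec:IR} expresses the correlation function of the configuration model as an integral of fixed dimension. Section~\ref{sec:max} proves Theorem~\ref{th2}, which locates the maxima of the integrand. Section~\ref{sec:AA} evaluates the integral and then passes to simple graphs.

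\subsection{Notations}
For $S\subset\{1,\dots,2m\}$, $\psi_S$ is the product of the $\psi_a$, $a\in S$, in increasing order. An element $h\in\G_m$ is identified with its vector of coefficients, and $\bar h$ is the conjugate vector. The scalar product $(\cdot,\cdot)$ is antilinear in the first argument. The even part of $\G_m$ is $\G_m^0$; it is commutative and has dimension $D=2^{2m-1}$. We put $\omega_j=\psi_{2j-1}\psi_{2j}$.

Copies of the set of generators are denoted by $\psi'$, $\phi$, $\psi^y$. All generators anti-commute. An integral over several copies extracts the coefficient of the product of their top monomials. A unitary change of generators preserves the norm and multiplies $\int h$ by its determinant. We use the standard formulas
\begin{equation}\label{gauss}
\int e^{\sum_{y,z}M_{yz}\psi^y_1\psi^z_2}=\det M,\qquad
\int e^{\frac12\psi'^TM\psi'+\psi^TR\psi'}d\psi'=\Pf M\; e^{\frac12\psi^TRM^{-1}R^T\psi}.
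\end{equation}
In the second one $M$ is antisymmetric and invertible; the constant term of its left side is $\Pf M$ for singular $M$ too.

For $h\in\G_m^0$ with $\int h^d\ne0$ we introduce the bilinear form
\[
B_h(\delta,\delta')=\int h^{d-2}\delta\,\delta'\Big/\int h^d ,\qquad \delta,\delta'\in\G_m,
\]
and identify it with its matrix in the basis $\psi_S$. The letter $C$ stands for constants that do not depend on the size of the graph.

\section{Integral representation for $\CF_m$}\label{sec:IR}
We work in the configuration model \cite{Bo}. Each of the $n$ vertices carries $d$ half-edges, and the half-edges are paired uniformly at random. A loop adds $2$ to the diagonal of $A$. Expectation in this model is denoted by $\E_*$.

Let $F$ be a fixed set of disjoint pairs of half-edges, possibly empty. We view it as a multigraph with $\abs F$ edges and $v$ non-isolated vertices. Let $\mathbf 1_F$ be the indicator that the pairing contains $F$, and put
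\[
\CF_{m,F}=\E_*\Bigl\{\mathbf 1_F\prod_{j=1}^m\det(\lambda_j-A)\Bigr\}.
\]

Define $\theta\in(0,\pi)$ by $\lambda_0=d\cos\theta$. Consider the kernel $K=\prod_{j=1}^mK_j$, where
\begin{equation}\label{K}
\begin{split}
K_j(\psi,\psi')&=\sin\theta\,\exp\Bigl\{\frac{\cos\theta\,(\omega_j+\omega_j')-\psi_{2j-1}\psi'_{2j}-\psi'_{2j-1}\psi_{2j}}{\sin\theta}\Bigr\}\\
&=\sin\theta\,(1-\omega_j\omega_j')+\cos\theta\,(\omega_j+\omega_j')-\psi_{2j-1}\psi'_{2j}+\psi_{2j}\psi'_{2j-1}.
\end{split}
\end{equation}
Write $K=\sum K_{SS'}\psi_S\psi'_{S'}$ and identify $K$ with the matrix $(K_{SS'})$. The commuting variables of integration range over the real linear space
\[
\Rs=\{h\in\G_m^0:\ K\bar h=h\}.
\]
The anti-commuting ones are $D$ new generators $\xi_S$, indexed by the sets of odd size. We put $\chi=\sum_S\xi_S\psi_S$. Brackets $\langle\cdot\rangle$ denote the normalized Gaussian integral over $\xi$ with $\langle\xi_S\xi_{S'}\rangle=-K_{SS'}$. Finally, let $\varepsilon=\sum_j(\lambda_j-\lambda_0)\omega_j/\sin\theta$ and
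\begin{gather*}
P(h)=c^{-m}\int h^d,\qquad P_X(h)=c^{-m}\int e^{\varepsilon}h^d,\\
P_{X,F}(h)=c^{-mv}\int\prod_{y}e^{\varepsilon(\psi^y)}h(\psi^y)^{d-\deg_Fy}\prod_{yz\in F}K(\psi^y,\psi^z),
\end{gather*}
where $y$ runs over the $v$ vertices of $F$.

\begin{prop}\label{prop:IR}
The space $\Rs$ is the real span of an orthonormal basis of $\G_m^0$, and
\begin{equation}\label{IR}
\CF_{m,F}=\frac{\mathsf k_n}{(nd)^{\abs F}}\Bigl(\frac{nd}{2\pi}\Bigr)^{D/2}\int_{\Rs}
\Bigl\langle P_{X,F}\Bigl(h+\frac{\chi}{\sqrt{nd}}\Bigr)P_X\Bigl(h+\frac{\chi}{\sqrt{nd}}\Bigr)^{n-v}\Bigr\rangle
e^{\frac{nd}{2}(1-\norm h^2)}dh,
\end{equation}
where $dh$ is the Lebesgue measure and
\begin{equation}\label{kn}
\mathsf k_n=\frac{(nd/e)^{nd/2}}{(nd-1)!!}\,e^{nmV(\lambda_0)}=\frac{1+o(1)}{\sqrt2}\,e^{nmV(\lambda_0)} .
\end{equation}
\end{prop}

\begin{rem}
The coefficients of $h$ and $\chi$ play the role of the matrices $Q_{p,s}$ and $\Xi_{p,s}$ of \cite{Af19}. We have moved the energy $\lambda_0$ from the vertices to the edges, as in the secular equation of a quantum graph \cite{KoSm}. As a result $P$ does not depend on $\lambda_0$, and no deformation of $\Rs$ will be needed.
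\end{rem}

\subsection{Proof of Proposition \ref{prop:IR}}
For $m=1$, in the basis $1,\omega_1,\psi_1,\psi_2$,
\begin{equation}\label{K1}
K=\begin{pmatrix}\sin\theta&\cos\theta\\ \cos\theta&-\sin\theta\end{pmatrix}\oplus\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\end{equation}
For general $m$, the matrix $K$ is the $m$th tensor power of \eqref{K1} multiplied by a diagonal matrix of signs $(-1)^{p(p-1)/2}$. Here $p$ is the number of pairs $\{2j-1,2j\}$ which meet $S$ in exactly one point. So $K$ is real orthogonal and preserves parity. Since $K(\psi,\psi')=K(\psi',\psi)$, its even block is symmetric and its odd block is antisymmetric.

Let $\mathcal E_\pm$ be the real eigenspaces of the even block for the eigenvalues $\pm1$. Then $\Rs=\mathcal E_+\oplus i\mathcal E_-$, which proves the first assertion. Moreover, if $h$ is a standard Gaussian vector of $\Rs$, then $\E_h hh^T$ is the even block of $K$. Hence the even element $g=h+\chi$ satisfies
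\begin{equation}\label{cov}
\E_h\langle g(\psi)g(\psi')\rangle=K(\psi,\psi').
\end{equation}

Every vertex has degree $d$. Therefore, with $E_{yz}$ the matrix units,
\[
\lambda_j-A=(\lambda_j-\lambda_0)I+\sum_{\text{edges }yz}\bigl(\cos\theta\,(E_{yy}+E_{zz})-E_{yz}-E_{zy}\bigr).
\]
Divide by $\sin\theta$ and apply the first formula of \eqref{gauss} for each $j$. This gives
\[
\prod_{j=1}^m\det(\lambda_j-A)=(\sin\theta)^{nm(1-d/2)}\int\prod_{y=1}^ne^{\varepsilon(\psi^y)}\prod_{\text{edges }yz}K(\psi^y,\psi^z).
\]
Now we make the Hubbard--Stratonovich transformation. The elements $g(\psi^y)$ commute, so Wick's formula holds for them without signs. By \eqref{cov}, the sum of $\prod K(\psi^y,\psi^z)$ over all pairings of the half-edges not used by $F$ equals
\[
\E_h\Bigl\langle\prod_{y=1}^ng(\psi^y)^{d-\deg_Fy}\Bigr\rangle .
\]
The integrals at the vertices outside $F$ factorize. Since $c(\sin\theta)^{1-d/2}=e^{V(\lambda_0)}$ by \eqref{V}, we obtain
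\[
\CF_{m,F}=\frac{e^{nmV(\lambda_0)}}{(nd-1)!!}\,\E_h\bigl\langle P_{X,F}(g)P_X(g)^{n-v}\bigr\rangle .
\]
The expression in brackets is homogeneous in $g$ of degree $nd-2\abs F$. Replacing $h$ by $\sqrt{nd}\,h$ gives \eqref{IR}, and \eqref{kn} is Stirling's formula. \qed

\section{Maxima of the integrand}\label{sec:max}
In this section we prove Theorem~\ref{th2}, so $m$ is an arbitrary positive integer.

\subsection{The inequality}
The idea is to read the passage from determinants to Grassmann integrals backwards. A high power of $\abs{\int h^d}$ is bounded by a moment of a sparse determinant. An upper bound for the latter needs only the local structure of the graph, as in McKay's bound for spanning trees \cite{Mc83}.

\begin{lem}\label{lem:ineq}
Inequality \eqref{ineq} holds.
\end{lem}

\begin{proof}
Let $\norm h=1$. Take $N$ copies of the generators and put $H=\prod_{y=1}^Nh(\psi^y)\in\G_{mN}$. Permutations of the copies act unitarily on $\G_{mN}$. They fix the unit vector $H$, because $h$ is even. Let $\tau\in\G_{mN}^{\otimes d}$ be the real vector with coordinates
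\begin{equation}\label{tau}
\tau_{S_1,\dots,S_d}=\int\psi_{S_1}\cdots\psi_{S_d}.
\end{equation}
Then $(\tau,H^{\otimes d})=(\int h^d)^N$. Let $\pi_1,\dots,\pi_d$ be independent uniform permutations of the copies. The operator $\E\,\pi_1\otimes\dots\otimes\pi_d$ is an orthogonal projection which fixes $H^{\otimes d}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\abs{\int h^d}^{2N}\le\E\,(\tau,\pi_1\otimes\dots\otimes\pi_d\,\tau).
\end{equation}
Expand the product $\prod_a(\pi_1\psi_a+\dots+\pi_d\psi_a)$, taken over all $2mN$ generators in their order. Collecting the factors with the same $\pi_i$, we get $\sum\tau_{S_1,\dots,S_d}\,\pi_1(\psi_{S_1})\cdots\pi_d(\psi_{S_d})$. Integration shows that the scalar product in \eqref{CS} equals $(\det M)^{2m}$, where $M$ is the sum of the $d$ permutation matrices of size $N$.

Let $\hat M=\left(\begin{smallmatrix}0&M\\M^T&0\end{smallmatrix}\right)$. It is the adjacency matrix of a bipartite $d$-regular multigraph. Given $\eta>0$, choose a polynomial $p$, of degree $R\ge1$, such that
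\[
p(x)\ge\log\abs x\ \text{ on }[-d,d],\qquad \int p\rho\le V(0)+\eta .
\]
Then $2\log\abs{\det M}\le\tr p(\hat M)$. If the ball of radius $R$ around $y$ is a tree, then $p(\hat M)_{yy}=\int p\rho$, since $\rho$ is the spectral density of the $d$-regular tree. Otherwise the ball contains a cycle of length at most $2R+1$, where a double edge counts as a cycle.

Let $Z$ be the largest number of vertex-disjoint cycles of length at most $2R+1$. Every such cycle meets a family of this maximal size. So there are at most $CZ$ exceptional vertices $y$, and
\[
\abs{\det M}\le(ce^{\eta})^Ne^{CZ}.
\]
Any $s$ prescribed values of the permutations occur with probability at most $(e/N)^s$. There are at most $(dN)^l$ possible cycles of length $l$ with edges labelled by $1,\dots,d$. Hence
\[
\mathbf P\{Z\ge z\}\le\frac1{z!}\Bigl(\sum_{l\le2R+1}(ed)^l\Bigr)^z .
\]
Every exponential moment of $Z$ is therefore bounded uniformly in $N$. Thus \eqref{CS} is at most $C(ce^\eta)^{2mN}$. Take the $2N$th root, let $N\to\infty$, and then let $\eta\to0$.
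\end{proof}

\subsection{The case of equality}
Call a non-zero $h\in\G_m^0$ \emph{extremal} if it gives equality in \eqref{ineq}. Call it \emph{Gaussian} if $h=\beta\exp\{\frac12\psi^T\Omega\psi\}$ with $\Omega$ antisymmetric. The first variation at an extremal $h$ of norm one gives
\begin{equation}\label{EL}
B_h(h,\delta)=(h,\delta)\ \text{ for all }\delta,\qquad\text{that is,}\quad B_hh=\bar h .
\end{equation}

A unitary change of generators brings a Gaussian element to the form $\beta\prod_j(1+\gamma_j\omega_j)$ with $\gamma_j\ge0$. For this element
\[
\abs{\int h^d}\Big/\norm h^d=\prod_jd\gamma_j(1+\gamma_j^2)^{-d/2}.
\]
Each factor is at most $c$, with equality only for $\gamma_j=q^{-1/2}$. So a Gaussian element is extremal exactly when $\sqrt q\,\Omega$ is unitary. It remains to show that every extremal element is Gaussian.

We record the form of $B_h$. For $m=1$ and $h=\beta(1+\gamma\omega_1)$,
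\begin{equation}\label{B1}
B_h=\frac1{d\beta^2\gamma}\left[\begin{pmatrix}(d-2)\gamma&1\\1&0\end{pmatrix}\oplus\begin{pmatrix}0&1\\-1&0\end{pmatrix}\right].
\end{equation}
For a product of such elements over $j=1,\dots,m$, the matrix $B_h$ is the tensor product of the matrices \eqref{B1}, multiplied by the same diagonal matrix of signs as $K$.

\begin{lem}\label{lem:local}
Every extremal element sufficiently close to a given Gaussian extremal element is Gaussian.
\end{lem}

\begin{proof}
We may assume that the given element is $g=d^{-m/2}\prod_j(\sqrt q+\omega_j)$. Up to a scalar, nearby elements have the form $g+\delta$ with even $\delta\perp g$. By \eqref{EL},
\begin{equation}\label{second}
\log\frac{\abs{\int(g+\delta)^d}}{c^m\norm{g+\delta}^d}=-\frac d2\bigl(\norm\delta^2-q\,\Re B_g(\delta,\delta)\bigr)+O(\norm\delta^3).
\end{equation}
For $\beta^2=q/d$ and $\gamma=q^{-1/2}$, the even block of \eqref{B1} has singular values $1$ and $q^{-1}$. The odd block has the double singular value $q^{-1/2}$. So on $\G_m^0\cap g^\perp$ the symmetric form $B_g$ has singular values $q^{-p}$, $1\le p\le m$, with multiplicities $\binom{2m}{2p}$.

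Since $q>1$, Takagi's factorization shows that the real quadratic form in \eqref{second} is non-positive, with a kernel of real dimension $\binom{2m}2$. The Gaussian extremal elements, modulo scalars, form a manifold $U(2m)/Sp(m)$ of the same dimension. The left side of \eqref{second} vanishes on this manifold and has a negative definite transversal Hessian. It is therefore negative at all the other nearby points.
\end{proof}

The next step produces new extremal elements by reflection positivity, in the form used by Lieb \cite{Li89}. Denote the generators of $\G_{2m}$ by $\phi_1,\dots,\phi_{2m},\psi_1,\dots,\psi_{2m}$. Let $\tilde\psi_S$ be the monomial $\psi_S$ written in reverse order. The even elements of $\G_{2m}$ are exactly
\[
H[Q]=\sum_{S,S'}Q_{SS'}\phi_S\tilde\psi_{S'},
\]
where the matrix $Q$ preserves parity. We have $\norm{H[Q]}^2=\tr QQ^*$.

\begin{lem}\label{lem:RP}
If $H[Q]$ is extremal, then so is $H[(QQ^*)^{1/2}]$.
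\end{lem}

\begin{proof}
Each product $\phi_{S_i}\tilde\psi_{S_i'}$ occurring in $H[Q]$ is even. Hence
\[
\prod_{i=1}^d\phi_{S_i}\tilde\psi_{S'_i}=\phi_{S_1}\cdots\phi_{S_d}\,\tilde\psi_{S'_d}\cdots\tilde\psi_{S'_1}.
\]
It follows that $\int H[Q]^d=(-1)^m(\tau,Q^{\otimes d}\tau)$, where $\tau$ is the vector \eqref{tau} for $\G_m$. Put $Q_1=(QQ^*)^{1/2}$ and $Q_2=(Q^*Q)^{1/2}$. Then $Q=Q_1^{1/2}UQ_2^{1/2}$ with $U$ unitary, so
\[
\abs{(\tau,Q^{\otimes d}\tau)}^2\le(\tau,Q_1^{\otimes d}\tau)\,(\tau,Q_2^{\otimes d}\tau).
\]
The elements $H[Q_1]$ and $H[Q_2]$ are even and have the same norm as $H[Q]$. By Lemma~\ref{lem:ineq} for $\G_{2m}$, both of them must be extremal.
\end{proof}

We also need the standard description of pure quasi-free states. Let $\partial_a$ be the adjoint of left multiplication by $\psi_a$. A \emph{field operator} is a linear combination of the $\psi_a$ and $\partial_a$. A unit vector $h\in\G_m^0$ \emph{obeys Wick's rule} if
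\begin{equation}\label{wick}
(h,\ell_1\cdots\ell_{2s}h)=\Pf\bigl((h,\ell_i\ell_jh)\bigr)_{i<j}
\end{equation}
for all $s$ and all field operators $\ell_i$. This holds if and only if $h$ is annihilated by a $2m$-dimensional space of field operators; see \cite[Section 2]{BLS}.

A Gaussian unit vector is annihilated by the operators $\partial_a-(\Omega\psi)_a$, so it obeys Wick's rule. Conversely, suppose that $h$ obeys Wick's rule and $\int h^d\ne0$. No non-zero linear combination of the $\psi_a$ annihilates $h$, for it would divide $h$ and force $h^2=0$. So the annihilating space has a basis of the form $\partial_a-(\Omega\psi)_a$. The anticommutators of these operators are scalars which annihilate $h$, hence $\Omega$ is antisymmetric. Then all the $\partial_a$ annihilate $e^{-\frac12\psi^T\Omega\psi}h$, and $h$ is Gaussian.

\begin{proof}[End of the proof of Theorem \ref{th2}]
Let $h$ be an extremal element of norm one, and let $g$ be as in the proof of Lemma~\ref{lem:local}. We rotate two sets of variables into each other, a device taken from \cite{Li90}. Put
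\[
H_t=g(\phi\cos t-\psi\sin t)\,h(\phi\sin t+\psi\cos t)=H[Q_t],\qquad \hat H_t=H[(Q_tQ_t^*)^{1/2}].
\]
The element $H_t$ is extremal, being a unitary transform of $H_0=g(\phi)h(\psi)$. By Lemma~\ref{lem:RP}, so is $\hat H_t$.

At $t=0$ we have $(Q_0Q_0^*)^{1/2}=gg^*$. So $\hat H_0=g(\phi)\,d^{-m/2}\prod_j(\sqrt q-\omega_j)$, which is Gaussian whatever $h$ is. By continuity and Lemma~\ref{lem:local}, $\hat H_t$ is Gaussian for some small $t>0$.

Let $\ell_1,\dots,\ell_{2s}$ be field operators in the variables $\phi$. Then
\[
(H_t,\ell_1\cdots\ell_{2s}H_t)=\tr(\ell_1\cdots\ell_{2s}Q_tQ_t^*)=(\hat H_t,\ell_1\cdots\ell_{2s}\hat H_t),
\]
so these expectations satisfy \eqref{wick}. On the other hand, undoing the rotation turns $\ell_i$ into $\ell_i\cos t+\ell_i'\sin t$, where $\ell_i'$ is the same operator in the variables $\psi$. Therefore
\[
(H_t,\ell_1\cdots\ell_{2s}H_t)=\sum_{I}\operatorname{sgn}(I)\,(\cos t)^{2s-\abs I}(\sin t)^{\abs I}\,(g,\ell_{I^c}g)\,(h,\ell_Ih).
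\]
Here $I$ runs over the even subsets of $\{1,\dots,2s\}$, $\ell_I$ is the ordered product, and $\operatorname{sgn}(I)$ is the sign of the shuffle $(I^c,I)$.

The Pfaffian of the matrix $\cos^2t\,(g,\ell_i\ell_jg)+\sin^2t\,(h,\ell_i\ell_jh)$ has the same expansion, with each expectation replaced by the corresponding Pfaffian. Since $g$ obeys Wick's rule and $\sin t\ne0$, induction on $s$ shows that $h$ obeys it too. Hence $h$ is Gaussian.
\end{proof}

\section{Asymptotic analysis}\label{sec:AA}
We return to $m=2k$ and apply Laplace's method to \eqref{IR}. The exponential part of the integrand is $e^{nf(h)}$, where
\[
e^{f(h)}=P(h)\,e^{\frac d2(1-\norm h^2)} .
\]
By Theorem~\ref{th2}, $\abs{e^{f(h)}}\le1$, with equality exactly at the extremal elements of norm one. We first find those which lie in $\Rs$.

Put
\[
\gamma=\frac{\cos\theta-u}{\sin\theta},\qquad \beta^2=\frac1{du\gamma},\qquad
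h_r=\prod_{j\le r}\beta(1+\gamma\omega_j)\prod_{j>r}\bar\beta(1+\bar\gamma\omega_j),\quad 0\le r\le m .
\]
From $u+\bar u=d\cos\theta/q$ and $\abs u^2=1/q$ we get
\begin{equation}\label{gamma}
\abs\gamma^2=\frac1q,\qquad\abs\beta^2=\frac qd,\qquad \frac1{d\gamma\sin\theta}=V'(\lambda_0)+i\pi\rho(\lambda_0).
\end{equation}
In particular, $h_r$ is extremal and has norm one.

The substitutions $\psi\to W\psi$, $W\in Sp(m)$, preserve the norm, the integral and the kernel $K$. Hence they preserve $\Rs$ and $f$. Let $\Orb_r$ be the orbit of $h_r$. Its elements are proportional to $\exp\{\frac12\psi^TJ\Gamma\psi\}$ with
\begin{equation}\label{Gamma}
\Gamma=W^*\diag\{\gamma I_{2r},\bar\gamma I_{2m-2r}\}W .
\end{equation}
Thus $\Orb_r$ is a quaternionic Grassmannian of dimension $4r(m-r)$. The constant term of $h$ does not change along an orbit, so $\Orb_r$ and $-\Orb_r$ are disjoint.

\begin{lem}\label{lem:stat}
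The set of $h\in\Rs$ with $\abs{e^{f(h)}}=1$ is the union of the manifolds $\pm\Orb_r$, $0\le r\le m$. For $h\in\pm\Orb_r$, the matrix $T=KB_h$ has an orthonormal eigenbasis. Its eigenvalues are $u^p\bar u^s$, each repeated $\binom{2r}p\binom{2m-2r}s$ times, and the corresponding eigenvectors have the parity of $p+s$.
\end{lem}

\begin{proof}
By \eqref{EL}, an extremal $h$ of norm one lies in $\Rs$ if and only if $KB_hh=h$.

Consider one pair of generators and $h=\beta(1+\gamma\omega_1)$. The scalar factor in \eqref{B1} equals $u$. By \eqref{u},
\[
q\gamma\sin\theta+\cos\theta=u^{-1},\qquad q\gamma\cos\theta-\sin\theta=\gamma u^{-1},
\]
which means that $Th=h$. So $h\in\Rs$, and $(h,T\delta)=B_h(h,\delta)=(h,\delta)$ for all $\delta$. The even vector orthogonal to $h$ is therefore an eigenvector. Its eigenvalue is the determinant of the even block of $T$, which is $u^2$. The odd block of $T$ is $uI$.

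For $h=h_r$ the sign matrices in $K$ and $B_h$ cancel. So $T$ is the tensor product of $r$ such matrices and $m-r$ conjugate ones. This gives the spectrum of $T$, and shows that $\pm\Orb_r\subset\Rs$.

Conversely, let $h\in\Rs$ be extremal of norm one. By Theorem~\ref{th2}, $h$ is proportional to $\exp\{\frac12\psi^TJ\Gamma\psi\}$, where $\sqrt q\,\Gamma$ is unitary and $J\Gamma$ is antisymmetric. The equation $KB_hh=h$ says that $\int K(\psi,\psi')h(\psi')^qd\psi'$ is a non-zero multiple of $h$. Its constant term is non-zero, so $\cot\theta+q\Gamma$ is invertible, and \eqref{gauss} gives
\[
\Gamma=\cot\theta-(\sin\theta)^{-2}(\cot\theta+q\Gamma)^{-1}.
\]
For $G=\cos\theta-\Gamma\sin\theta$ this reads $qG+G^{-1}=\lambda_0$. Hence every eigenvalue of $\Gamma$ is $\gamma$ or $\bar\gamma$.

The two eigenspaces are orthogonal, because $\Gamma$ is normal. They are also orthogonal for the symplectic form $J$, because $J\Gamma$ is antisymmetric. So they are quaternionic subspaces, and $\Gamma$ has the form \eqref{Gamma}. Finally, two proportional unit vectors of $\Rs$ agree up to a sign.
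\end{proof}

\begin{lem}\label{lem:hess}
Let $h\in\pm\Orb_r$, let $t$ be real, and let $\delta\in\Rs$ be orthogonal to $h$. Then
\begin{equation}\label{hess}
f(h+th+\delta)=f(h)-dt^2-\frac d2\bigl(\delta,(1-qT)\delta\bigr)+O\bigl(\abs t^3+\norm\delta^3\bigr).
\end{equation}
The complex span of the tangent space to the orbit is $\ker(1-qT)$. The real part of the quadratic form in \eqref{hess} is negative definite on the normal space.
\end{lem}

\begin{proof}
For $\delta\in\Rs$ we have $B_h(\delta,\delta)=(\delta,T\delta)$. So \eqref{hess} follows from \eqref{EL} and the binomial formula.

By Lemma~\ref{lem:stat}, $qT$ is a normal operator on $\G_m^0\cap h^\perp$. Its eigenvalues are $qu^p\bar u^s$ with $p+s\ge2$, and they lie in the closed unit disc. Since $q>1$ and $u$ is not real, such an eigenvalue equals $1$ only for $p=s=1$. Hence $\Re(\delta,(1-qT)\delta)\ge0$, with equality only on $\ker(1-qT)$. This kernel has complex dimension $4r(m-r)$. It contains the tangent space, because $f$ is constant on the orbit. The dimensions agree, and the lemma follows.
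\end{proof}

\subsection{Configuration model}
Put $\mathsf N_n=a_k^*\,b_k\,(\nu n)^{2k^2}\exp\{n\sum_jV(\lambda_j)\}$.

\begin{prop}\label{prop:conf}
For every fixed $F$ we have $\CF_{m,F}=O(n^{-\abs F}\mathsf N_n)$. If $F$ is a union of $s\ge0$ vertex-disjoint cycles of lengths $l_1,\dots,l_s\ge1$, then
\[
\CF_{m,F}=(nd)^{-\abs F}\,\mathsf N_n\bigl(w_{l_1}\cdots w_{l_s}\Phi_k(X)+o(1)\bigr).
\]
\end{prop}

\begin{proof}
\emph{Localization.} Odd powers of $\chi$ integrate to zero over $\psi$, and $\varepsilon=O(n^{-1})$. Hence
\begin{equation}\label{expand}
P_X\Bigl(h+\frac\chi{\sqrt{nd}}\Bigr)=P_X(h)+\frac q{2n}\,c^{-m}\int h^{d-2}\chi^2+O(n^{-2}).
\end{equation}
All the terms except the first are polynomials in $h$ whose monomials have degree at least two in $\xi$. So the binomial expansion of a power of \eqref{expand} stops at order $D/2$. The bracket in \eqref{IR} is therefore $P_X(h)^{n-v-D/2}$ times a polynomial in $h$ with bounded degree and bounded coefficients.

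We also have $\abs{P_X(h)-P(h)}\le C\norm h^d/n$. By Theorem~\ref{th2} and Lemma~\ref{lem:stat}, the integral over the complement of a fixed small neighborhood of $\bigcup_r\pm\Orb_r$ is exponentially small.

Inside this neighborhood the integrand is $e^{nf(h)}g_n(h)$. By \eqref{expand}, $g_n$ converges uniformly to the continuous function
\begin{equation}\label{g}
g(h)=\frac{P_{0,F}(h)}{P(h)^v}\cdot\Bigl\langle e^{\frac q2B_h(\chi,\chi)}\Bigr\rangle\cdot\lim_{n\to\infty}\Bigl(\frac{P_X(h)}{P(h)}\Bigr)^n .
\end{equation}
Rescale the coordinates normal to an orbit by $n^{-1/2}$. Lemma~\ref{lem:hess} supplies a Gaussian majorant, so dominated convergence applies. Together with the factor $(nd/2\pi)^{D/2}$, the orbit $\Orb_r$ contributes $O(n^{2r(m-r)})$. This proves the first assertion and shows that only $\pm\Orb_k$ matter. These two orbits contribute equally, since $nd$ is even. On $\Orb_k$ we have $P(h)=1$.

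\emph{Commuting directions.} The radial direction in \eqref{hess} gives the factor $2^{-1/2}$. Together with the factor $2^{-1/2}$ in \eqref{kn}, it cancels the factor $2$ from the two orbits.

The remaining normal directions give $\prod(1-q\sigma)^{-1/2}$, with principal branches. Here $\sigma$ runs over the eigenvalues of $T$ on $\G_m^0$ other than $1$ and $1/q$. For $r=k$ the spectrum is symmetric under conjugation. So this product is the part of $a_k^*$ with even $p+s$.

\emph{Anti-commuting directions.} We have $B_h(\chi,\chi)=-\sum\xi_S\xi_{S'}(B_h)_{SS'}$. Gaussian integration shows that $\langle e^{\frac z2B_h(\chi,\chi)}\rangle$ is the polynomial in $z$ which equals $1$ at $z=0$ and whose square is $\det(1-zT_{\rm odd})$. Here $T_{\rm odd}$ is the odd block of $T$.

For odd $p+s$ the multiplicity $\binom{2k}p\binom{2k}s$ is even, and the pairs $(p,s)$ and $(s,p)$ give conjugate factors. Hence the value at $z=q$ is the part of $a_k^*$ with odd $p+s$.

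\emph{The cycles.} The first factor in \eqref{g} is constant on $\Orb_k$. At $h_k$ it is a product over $j$ and over the cycles. For $j\le k$, each vertex of a cycle carries $ue^{(d-2)\gamma\omega_j}$, and $2\cos\theta+(d-2)\gamma\sin\theta=u+u^{-1}$. By \eqref{gauss} and \eqref{K}, a cycle of length $l$ with adjacency matrix $A_l$ gives
\[
u^l\det(u+u^{-1}-A_l)=(1-u^l)^2 .
\]
For $j>k$ it gives the conjugate number. The product over $j$ is $w_l$.

\emph{The shifts.} At the point \eqref{Gamma} of $\Orb_k$, formula \eqref{gauss} gives
\[
\frac{P_X(h)}{P(h)}={\det}^{1/2}\Bigl(1+\frac{X\Gamma^{-1}}{nd\rho(\lambda_0)\sin\theta}\Bigr).
\]
By \eqref{gamma}, the last factor in \eqref{g} equals
\[
\exp\Bigl\{\frac{V'(\lambda_0)}{\rho(\lambda_0)}\sum_jx_j+\frac{i\pi}2\tr XW^*\Sigma W\Bigr\}.
\]
The first term in the exponent turns $e^{nmV(\lambda_0)}$ into $e^{n\sum_jV(\lambda_j)}(1+o(1))$. The average of the remaining factor over the orbit is $\Phi_k(X)$.

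\emph{The volume of the orbit.} The tangent directions leave the factor $(nd/2\pi)^{2k^2}\operatorname{vol}\Orb_k$. A tangent vector at $h_k$ is described by a quaternionic $k\times k$ matrix $Y$. Writing quaternions as $2\times2$ complex matrices, we have
\[
\dot\Gamma=(\gamma-\bar\gamma)\begin{pmatrix}0&Y^*\\Y&0\end{pmatrix},\qquad
\dot h=\sum_{a\le2k<b}(J\dot\Gamma)_{ab}\,\psi_a\psi_b\,h_k .
\]
The vectors $\psi_a\psi_bh_k$ in this sum are orthogonal and have norm $\abs\beta^2=q/d$. Let $\abs Y$ be the Euclidean norm of the $4k^2$ real coordinates of $Y$. Then
\[
\norm{\dot h}^2=8\,\frac{q^2}{d^2}\,(\Im\gamma)^2\abs Y^2=\frac{2\nu}{d}\abs Y^2 .
\]
In the metric $\abs Y^2$, the volume of the Grassmannian is the usual ratio of areas of unit spheres,
\[
\prod_{j=1}^k\frac{\abs{S^{4(k+j)-1}}}{\abs{S^{4j-1}}}=\pi^{2k^2}b_k .
\]
Hence $(nd/2\pi)^{2k^2}\operatorname{vol}\Orb_k=b_k(\nu n)^{2k^2}$. Multiplying all the factors proves the second assertion.
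\end{proof}

\subsection{Simple graphs}
Let $Z$ be the number of cycles of length one or two in the configuration model. Conditioned on $Z=0$, the graph is uniform among the simple $d$-regular graphs, and $\mathbf P\{Z=0\}\to e^{-q/2-q^2/4}$ \cite{Bo}. Put $\Delta=\prod_j\det(\lambda_j-A)$. We compute the factorial moments of $Z$ under the weight $\Delta$, as in small subgraph conditioning \cite{Ja}.

The quantity $\E_*\{\binom Zs\Delta\}$ is the sum of $\CF_{m,F}$ over all compatible sets of $s$ distinct short cycles, with $F$ their union. By symmetry $\CF_{m,F}$ depends only on the isomorphism type of $F$, and there are finitely many types.

If the cycles are not vertex-disjoint, then $\abs F>v$. Each such type has $O(n^v)$ placements, so these terms give $O(\mathsf N_n/n)$ by Proposition~\ref{prop:conf}. For the other terms, note that there are $ndq/2$ possible loops and $(1+o(1))(ndq)^2/4$ possible double edges. Therefore
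\begin{equation}\label{fact}
\lim_{n\to\infty}\mathsf N_n^{-1}\,\E_*\Bigl\{\binom Zs\Delta\Bigr\}=\frac{\kappa^s}{s!}\,\Phi_k(X),\qquad \kappa=\frac q2w_1+\frac{q^2}4w_2 .
\end{equation}

The Bonferroni inequality and the inequality of arithmetic and geometric means give
\[
\abs{\mathbf 1_{Z=0}-\sum_{s<R}(-1)^s\binom Zs}\le\binom ZR,\qquad
\abs\Delta\le\frac1m\sum_{j=1}^m\det(\lambda_j-A)^m ,
\]
where we used that $m$ is even. Apply \eqref{fact} to each $\det(\lambda_j-A)^m$, that is, with all the shifts equal to $x_j$. This changes $\mathsf N_n$ only by a bounded factor. Hence
\[
\limsup_{n\to\infty}\abs{\mathsf N_n^{-1}\,\E_*\{\mathbf 1_{Z=0}\,\Delta\}-\Phi_k(X)\sum_{s<R}\frac{(-\kappa)^s}{s!}}\le C\,\frac{\kappa^R}{R!},
\]
with $C$ independent of $R$. Let $R\to\infty$ and divide by $\mathbf P\{Z=0\}$. We obtain
\[
\CF_m=\mathsf N_n\,e^{q/2+q^2/4-\kappa}\bigl(\Phi_k(X)+o(1)\bigr).
\]
By \eqref{ak} this is assertion (i) of Theorem~\ref{th1}. Assertion (ii) is the case $X=0$. \qed

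\end{document}
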